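\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diag}{diag}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{MTone}{Main Theorem 1}
\newtheorem*{MTtwo}{Main Theorem 2}
\newtheorem*{MTonep}{Main Theorem 1$'$}
\newtheorem*{MTtwop}{Main Theorem 2$'$}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}

\title[The optimal Simons gap in arbitrary codimension]{The optimal Simons gap in arbitrary codimension and minimal Lagrangian submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a closed minimal submanifold of dimension $n\geq 6$ of a unit sphere, whose second fundamental form satisfies $|h|^2\leq n$, is totally geodesic or a Clifford hypersurface. No assumption is made on the codimension. This determines the best constant in Simons' gap theorem in these dimensions. For $n=3$ and for $n\geq 25$ we also determine the best constant for closed minimal Lagrangian submanifolds of $\mathbb{C}P^n$. It equals $(n+2)(n-1)/n$ and characterizes the Calabi torus.
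\end{abstract}

\maketitle

\section*{Introduction}

Nash's theorem \cite{Nash} realizes every Riemannian manifold as a submanifold, but gives little information on the shape of the realization. It is therefore natural to look for conditions on the metric which restrict that shape in every codimension. Chen's inequalities for the $\delta$-invariants \cite{Chen} are pointwise results of this kind. The classical global result is the gap theorem of Simons.

Let $M^n$ be a closed minimal submanifold of the unit sphere $\mathbb{S}^{n+m}$, with second fundamental form $h$. The function $S=|h|^2$ is intrinsic, by the equation of Gauss. Simons \cite{Simons} showed that $M^n$ is totally geodesic if $S<n/(2-1/m)$. For $m=1$ the constant is $n$. It is attained by the \emph{Clifford hypersurfaces}
\[
\mathbb{S}^k\big(\sqrt{k/n}\big)\times \mathbb{S}^{n-k}\big(\sqrt{(n-k)/n}\big)\subset\mathbb{S}^{n+1},\qquad 1\leq k\leq n-1,
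\]
and by no other hypersurface, as proved by Chern, do Carmo and Kobayashi \cite{CCK} and by Lawson \cite{Lawson}. In higher codimension, Li and Li \cite{LiLi} and Chen and Xu \cite{ChenXu} obtained the constant $2n/3$, which is attained only by the Veronese surface. This leaves the question whether, for $n\geq3$, the constant $n$ is valid in every codimension. Lu \cite{Lu} proved rigidity under the stronger assumption $S+\lambda_2\leq n$, where $\lambda_2$ is the second largest eigenvalue of the Gram matrix of the shape operators. See \cite{LiuYang} for recent work on conditions involving these eigenvalues.

Our first theorem answers the question for all $n\geq6$. We write $\Ric_0$ for the trace-free Ricci tensor.

\begin{MTone}
Let $M^n$, $n\geq 6$, be a closed connected minimal submanifold of a unit sphere of any dimension. Put $\kappa=4$ if $n\leq 8$ and $\kappa=3$ if $n\geq9$. Then
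\begin{equation}\label{eq:main}
\int_M (S-n)\big(S^2+\kappa\,|\Ric_0|^2\big)\geq 0 .
\end{equation}
If $S\leq n$ everywhere, then one of the following holds.
\begin{itemize}
\item[(1)] $S=0$ and $M^n$ is totally geodesic.
\item[(2)] $S=n$ and the image of $M^n$ is a Clifford hypersurface of a totally geodesic $\mathbb{S}^{n+1}$.
\end{itemize}
\end{MTone}

The proof is suggested by the geometry of ideal submanifolds. The constant $2n/3$ comes from a sharp matrix inequality \cite{LiLi}, whose extremal configuration is exactly the second fundamental form of a minimal $\delta(2)$-ideal Lagrangian submanifold. Such a form is supported on a plane distribution $\mathcal{D}_1$. Dekimpe, Van der Veken and Vrancken \cite{DVV} showed that, in $\mathbb{C}^n$, the failure of $\mathcal{D}_1$ to be totally geodesic is recorded by a map into the quaternionic projective space. In a positively curved ambient space and for $n\geq3$, the distributions $\mathcal{D}_1$ and $\mathcal{D}_1^\perp$ cannot both be totally geodesic. So the configuration which is worst for the algebraic term in Simons' formula forces the gradient term to be nonzero. We make this quantitative for an arbitrary second fundamental form, with the Ricci tensor in the role of $\mathcal{D}_1$.

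The same problem arises for closed minimal Lagrangian submanifolds of the complex projective space $\mathbb{C}P^n$ of holomorphic sectional curvature $4$. Here the first gap theorem is due to Chen and Ogiue \cite{ChenOgiue}, and the inequality of \cite{LiLi} gives the constant $2(n+1)/3$. The \emph{Calabi torus}
\[
\big\{[\sqrt{n}\,e^{is}y:1]\;\big|\; s\in\mathbb{R},\ y\in\mathbb{S}^{n-1}\subset\mathbb{R}^n\big\}\subset\mathbb{C}P^n
\]
is minimal and Lagrangian, with $S$ constantly equal to
\[
S_n=\frac{(n+2)(n-1)}{n}.
\]
Luo and Sun \cite{LuoSun} conjectured that $S_n$ is the best constant. Luo, Sun and Yin \cite{LSY} characterized the Calabi torus by a pinching condition which also involves the maximum of the cubic form. We confirm the conjecture in dimension three and in high dimensions.

\begin{MTtwo}
Let $M^n$ be a closed connected minimal Lagrangian submanifold of $\mathbb{C}P^n$, where $n=3$ or $n\geq25$. If $S\leq S_n$ everywhere, then $M^n$ is totally geodesic or its image is congruent to the Calabi torus.
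\end{MTtwo}

We do not settle the spherical problem for $n=3,4,5$, nor the Lagrangian problem for $4\leq n\leq24$. Non-sharp bounds for most of these dimensions are given at the end.

Section \ref{sec:prelim} fixes the notation and recalls the formulas of Simons and Berger. In Section \ref{sec:one} we combine them into an integral inequality, estimate its integrand pointwise and deduce Main Theorem 1. Section \ref{sec:two} sharpens the pointwise estimate for cubic forms and proves Main Theorem 2. In Section \ref{sec:reform} both theorems are restated as intrinsic obstructions to minimal isometric immersions.

\section{Preliminaries}\label{sec:prelim}

Submanifolds are immersed and need not be orientable. Tensors are written in orthonormal frames, and the squared norm of a tensor is the sum of the squares of all its components. The trace-free part of a symmetric matrix $X$ is denoted by $X_0$.

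\subsection{Minimal submanifolds}
We treat two situations together. We put $\varepsilon=0$ if $M^n$ is a minimal submanifold of a unit sphere, and $\varepsilon=1$ if $M^n$ is a minimal Lagrangian submanifold of $\mathbb{C}P^n$. Let $A_\alpha=(h^\alpha_{ij})$ be the shape operators with respect to an orthonormal normal frame. They are symmetric and trace-free. Define
\[
S=\sum_\alpha|A_\alpha|^2,\qquad P=\sum_\alpha A_\alpha^2,\qquad Q=\sum_{\alpha,\beta}\big(|[A_\alpha,A_\beta]|^2+\ip{A_\alpha}{A_\beta}^2\big).
\]
In both situations the equation of Gauss gives the sectional curvatures
\begin{equation}\label{eq:gauss}
K(e_i\wedge e_j)=1+k_{ij},\qquad k_{ij}=\sum_\alpha\big(h^\alpha_{ii}h^\alpha_{jj}-(h^\alpha_{ij})^2\big).
\end{equation}
Since $\sum_{j\neq i}k_{ij}=-P_{ii}$ in every frame, we have $\Ric=(n-1)I-P$ and $\Ric_0=-P_0$. By the equation of Codazzi, the components $T^\alpha_{ijk}$ of $T=\overline{\nabla}h$ are totally symmetric and trace-free in $i,j,k$. Simons' formula \cite{Simons,CCK,ChenOgiue} reads
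\begin{equation}\label{eq:simons}
\tfrac12\Delta S=|T|^2+(n+\varepsilon)S-Q .
\end{equation}

\subsection{Symmetric tensors}
For a trace-free symmetric matrix $X$ we set
\[
\cE(X)=\sum_\alpha\Big(\ip{A_\alpha}{X}^2+\tfrac12|[A_\alpha,X]|^2\Big).
\]
If $X=\diag(x_1,\dots,x_n)$, then expanding the squares and using $\tr X=\tr A_\alpha=0$ gives
\begin{equation}\label{eq:diag}
\sum_{i<j}(x_i-x_j)^2=n|X|^2,\qquad \sum_{i<j}k_{ij}(x_i-x_j)^2=-\cE(X).
\end{equation}
In a frame in which $P=\diag(p_1,\dots,p_n)$, the Ricci identity yields
\[
\sum_{i,j,k}P_{jk}\big(\nabla_i\nabla_jP_{ik}-\nabla_j\nabla_iP_{ik}\big)=\sum_{i<j}K(e_i\wedge e_j)(p_i-p_j)^2=n|P_0|^2-\cE(P_0).
\]
On a closed manifold, integration by parts then gives Berger's formula (see \cite{BergerEbin}) for the tensor $P$:
\begin{equation}\label{eq:berger}
\int_M\big(n|P_0|^2-\cE(P_0)\big)=\int_M\Big(|\operatorname{div}P|^2-\sum_{i,j,k}\nabla_iP_{jk}\nabla_jP_{ik}\Big).
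\end{equation}

We also need two standard estimates for totally symmetric tensors $C$ and $U$ on $\mathbb{R}^N$, of orders three and four. They follow by orthogonal projection onto the pure trace tensors:
\begin{equation}\label{eq:traces}
|C|^2\geq\frac{3}{N+2}\sum_k\Big(\sum_iC_{iik}\Big)^2,\qquad |U|^2\geq\frac{3}{N(N+2)}\Big(\sum_{i,j}U_{iijj}\Big)^2 .
\end{equation}

\subsection{Lagrangian submanifolds}
For a minimal Lagrangian submanifold we use the normal frame $Je_1,\dots,Je_n$. The cubic form $\sigma_{ijk}=\ip{h(e_i,e_j)}{Je_k}$ is totally symmetric and trace-free, and $A_k=(\sigma_{ijk})_{i,j}$. In particular,
\begin{equation}\label{eq:gram}
\ip{A_i}{A_j}=P_{ij}.
\end{equation}

\begin{remark}
In the $\delta(2)$-ideal case there is a frame in which the only nonzero components of $\sigma$, up to symmetry, are $\sigma_{111}=-\sigma_{122}$; see \cite{DVV}. Then $Q=\frac32S^2$, and $P$ is $S/2$ times the orthogonal projection onto $\mathcal{D}_1=\operatorname{span}\{e_1,e_2\}$. The integrand on the left of \eqref{eq:berger} equals $(n-2)S^2/2$ and comes entirely from the mixed sectional curvatures. In this case \eqref{eq:berger} is a weighted form of Walczak's integral formula for complementary distributions \cite{Walczak}.
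\end{remark}

\section{Proof of Main Theorem 1}\label{sec:one}

\subsection{An integral inequality}
We first show that the gradient terms of Simons' formula, weighted by $S$, dominate those of Berger's formula.

\begin{proposition}\label{prop:integral}
Let $M^n$ be closed. Assume that $0\leq\kappa\leq3$, or that $0\leq\kappa\leq4$ and $n\leq8$. Then
\[
\int_M\Big(SQ+\kappa\,\cE(P_0)-(n+\varepsilon)S^2-\kappa n|P_0|^2\Big)\geq0 .
\]
\end{proposition}

\begin{proof}
Define
\[
B_{ijk}=\sum_{\alpha,l}T^\alpha_{ijl}h^\alpha_{lk},\qquad t_i=\sum_jB_{ijj}=\tfrac12\nabla_iS .
\]
The tensor $B$ is symmetric and trace-free in its first two indices, and $\nabla_iP_{jk}=B_{ijk}+B_{ikj}$. Hence $\operatorname{div}P=t$. Decompose $B=B'+B''$ orthogonally, with $B'$ the total symmetrization of $B$. If $Z=\sum B_{ijk}B_{ikj}$, then $3|B'|^2=|B|^2+2Z$ and
\[
\sum_{i,j,k}\nabla_iP_{jk}\nabla_jP_{ik}=|B|^2+3Z=4|B'|^2-\tfrac12|B''|^2 .
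\]
Thus \eqref{eq:berger} becomes
\[
\int_M\big(n|P_0|^2-\cE(P_0)\big)=\int_MY,\qquad Y=|t|^2+\tfrac12|B''|^2-4|B'|^2 .
\]
Multiplying \eqref{eq:simons} by $S$ and integrating gives
\[
\int_M\big(SQ-(n+\varepsilon)S^2\big)=\int_M\big(S|T|^2+2|t|^2\big).
\]
It therefore suffices to prove that $\kappa Y\leq S|T|^2+2|t|^2$ at each point. We claim that
\begin{equation}\label{eq:hook}
|B''|^2\leq\tfrac49S|T|^2,\qquad \tfrac32|B''|^2+|t|^2\leq S|T|^2 .
\end{equation}

Suppose first that there is only one index $\alpha$, and choose the frame so that $A=\diag(a_1,\dots,a_n)$. Then $B_{ijk}=a_kT_{ijk}$, and so
\[
|B''|^2=\frac19\sum_{i,j,k}\big((a_i-a_j)^2+(a_j-a_k)^2+(a_k-a_i)^2\big)T_{ijk}^2,\qquad t_k=\sum_ia_iT_{iik}.
\]
The bracket is at most $3|A|^2$ if the three indices are distinct, at most $4|A|^2$ if exactly two agree, and zero if all agree. Put $\Sigma_1=\sum_kT_{kkk}^2$ and $\Sigma_2=\sum_{i\neq k}T_{iik}^2$, and let $\Sigma_3$ be the sum of $T_{ijk}^2$ over the ordered triples of distinct indices. Then
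\[
|T|^2=\Sigma_1+3\Sigma_2+\Sigma_3,\qquad |B''|^2\leq|A|^2\big(\tfrac43\Sigma_2+\tfrac13\Sigma_3\big),\qquad |t|^2\leq|A|^2(\Sigma_1+\Sigma_2),
\]
which gives \eqref{eq:hook} in this case.

In general, $B=\sum_\alpha B^\alpha$ is a sum of such tensors. Each left-hand side in \eqref{eq:hook} is the square of a seminorm of $B$ which does not depend on the frame. So \eqref{eq:hook} follows from the triangle inequality and $(\sum_\alpha|A_\alpha||T^\alpha|)^2\leq S|T|^2$.

The second inequality in \eqref{eq:hook} gives $3Y\leq S|T|^2+2|t|^2$. Next, $\sum_iB'_{iik}=\frac23t_k$, so \eqref{eq:traces} gives $|B'|^2\geq\frac{4}{3(n+2)}|t|^2$. For $n\leq8$ the first inequality in \eqref{eq:hook} then yields
\[
4Y\leq\frac89S|T|^2+\Big(4-\frac{64}{3(n+2)}\Big)|t|^2\leq S|T|^2+2|t|^2 .
\]
Smaller values of $\kappa\geq 0$ are allowed because the right-hand side is nonnegative.
\end{proof}

\subsection{An algebraic inequality}
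For a trace-free symmetric $n\times n$ matrix $A$ with $|A|=1$, define
\[
\mu_A=\tr A^3,\qquad f_A=A^2-\mu_AA-\tfrac1nI .
\]
So $f_A$ is the component of $A^2$ orthogonal to $I$ and $A$, and
\[
|f_A|^2=\ip{f_A}{A^2}=\tr A^4-\mu_A^2-\tfrac1n .
\]

\begin{lemma}\label{lem:matrices}
Let $n\geq3$, and let $A$, $C$ and $X$ be trace-free symmetric matrices, with $A$ and $C$ orthonormal.
\begin{itemize}
\item[(a)] One has $|f_A|^2+\frac12\mu_A^2\leq\frac12-\frac1n$, and the inequality is strict if $f_A=0$.
\item[(b)] The number $w_A(X)=|X|^2-\ip{A}{X}^2-\frac12|[A,X]|^2$ is nonnegative, and $\ip{f_A}{X}^2\leq|f_A|^2\,w_A(X)$.
\item[(c)] One has $|[A,C]|^2\leq2\ip{f_A}{C^2}+2\ip{f_C}{A^2}+\frac14(\mu_A^2+\mu_C^2)+\frac4n$.
\end{itemize}
\end{lemma}

\begin{proof}
We may assume that $A=\diag(a_1,\dots,a_n)$.

(a) We have to show that $\tr A^4-\frac12\mu_A^2\leq\frac12$. Let $a=\max|a_i|$. If $a^2\leq\frac12$, this follows from $\tr A^4\leq a^2$. Otherwise put $b=\sqrt{1-a^2}<a$ and $u=ab\leq\frac12$. Then
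\[
\tr A^4\leq a^4+b^4=1-2u^2,\qquad \mu_A^2\geq(a^3-b^3)^2=1-3u^2-2u^3,
\]
and therefore $\tr A^4-\frac12\mu_A^2\leq\frac12-\frac12u^2(1-2u)\leq\frac12$.

Since $A$ is trace-free, $\tr A^4\leq a^2\leq1-\frac1n$. The two inequalities cannot both be equalities, because equality in the first forces $a^2\leq\frac12$. If $f_A=0$, it follows that $\mu_A^2=\tr A^4-\frac1n<1-\frac2n$.

(b) Let $D$ be the diagonal part of $X$. As $(a_i-a_j)^2\leq2$,
\[
w_A(X)=|D|^2-\ip{A}{D}^2+\sum_{i\neq j}\big(1-\tfrac12(a_i-a_j)^2\big)X_{ij}^2\geq\big|D-\ip{A}{D}A\big|^2 .
\]
The matrix $f_A$ is diagonal and orthogonal to $A$, so $\ip{f_A}{X}=\ip{f_A}{D-\ip{A}{D}A}$. Now apply the Cauchy--Schwarz inequality.

(c) Expanding $|AC+CA-\frac12\mu_AC-\frac12\mu_CA|^2\geq0$ gives
\[
|AC+CA|^2\geq2\mu_A\ip{A}{C^2}+2\mu_C\ip{C}{A^2}-\tfrac14(\mu_A^2+\mu_C^2).
\]
Insert this in the identity $|[A,C]|^2=4\ip{A^2}{C^2}-|AC+CA|^2$. The claim follows from $\ip{A^2-\mu_AA}{C^2}=\ip{f_A}{C^2}+\frac1n$ and the same equation with $A$ and $C$ interchanged.
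\end{proof}

The quantities $S$, $P$, $Q$ and $\cE$ make sense for any finite family of trace-free symmetric matrices, and they are invariant under orthogonal transformations of the index $\alpha$. Let $\lambda_\alpha$ denote the positive eigenvalues of the Gram matrix $(\ip{A_\alpha}{A_\beta})$, counted with multiplicity.

\begin{proposition}\label{prop:algebra}
Let $n\geq3$, $S=1$ and $\kappa\in\{3,4\}$. Then $\cE(X)\leq|X|^2$ for every trace-free symmetric $X$, and
\begin{equation}\label{eq:algebra}
Q+\kappa\,\cE(P_0)\leq1+\kappa|P_0|^2-c_\kappa\Big(1-\sum_\alpha\lambda_\alpha^2\Big),\qquad c_3=\frac{n-8}{3n},\quad c_4=\frac{n-6}{2n}.
\end{equation}
If equality holds in \eqref{eq:algebra}, then the Gram matrix has rank one.
\end{proposition}

\begin{proof}
After diagonalizing the Gram matrix and discarding zero matrices, we have $A_\alpha=\sqrt{\lambda_\alpha}\,C_\alpha$, where the $C_\alpha$ are orthonormal and $\sum\lambda_\alpha=1$. Write $\mu_\alpha$, $f_\alpha$ and $w_\alpha$ for the quantities attached to $C_\alpha$. By Lemma \ref{lem:matrices}(b),
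\begin{equation}\label{eq:w}
|X|^2-\cE(X)=\sum_\alpha\lambda_\alpha w_\alpha(X)\geq0 .
\end{equation}
Since $\sum_{\beta\neq\alpha}\lambda_\beta C_\beta^2=P-\lambda_\alpha C_\alpha^2$, Lemma \ref{lem:matrices}(c) gives
\begin{align*}
Q-1&=\sum_{\alpha\neq\beta}\lambda_\alpha\lambda_\beta\big(|[C_\alpha,C_\beta]|^2-1\big)\\
&\leq\sum_\alpha\lambda_\alpha\Big(4\ip{f_\alpha}{P_0}-4\lambda_\alpha|f_\alpha|^2+(1-\lambda_\alpha)\big(\tfrac12\mu_\alpha^2+\tfrac4n-1\big)\Big).
\end{align*}
Part (b) of the lemma also shows that $4\ip{f_\alpha}{P_0}\leq\kappa\,w_\alpha(P_0)+\frac4\kappa|f_\alpha|^2$. Together with \eqref{eq:w}, this yields
\begin{align*}
Q+\kappa\,\cE(P_0)-1-\kappa|P_0|^2\leq{}&\sum_\alpha\lambda_\alpha(1-\lambda_\alpha)\Big(\frac4\kappa|f_\alpha|^2+\frac12\mu_\alpha^2+\frac4n-1\Big)\\
&-4\Big(1-\frac1\kappa\Big)\sum_\alpha\lambda_\alpha^2|f_\alpha|^2 .
\end{align*}
As $\kappa\leq4$, part (a) bounds the bracket in the first sum by $\frac4\kappa(\frac12-\frac1n)+\frac4n-1=-c_\kappa$. This proves \eqref{eq:algebra}.

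In the case of equality, all $f_\alpha$ vanish. By part (a), each bracket is then strictly less than $-c_\kappa$. Hence $\lambda_\alpha=1$ for every $\alpha$, so there is only one index.
\end{proof}

The two propositions now give the first theorem.

\begin{proof}[Proof of Main Theorem 1]
Our choice of $\kappa$ is allowed in Proposition \ref{prop:integral}, and it satisfies $c_\kappa\geq0$ because $n\geq6$. Applying Proposition \ref{prop:algebra} to the matrices $A_\alpha/\sqrt S$ where $S>0$, we see that the smooth function
\[
\Psi=S^3+\kappa S|P_0|^2-SQ-\kappa\,\cE(P_0)
\]
is nonnegative. Proposition \ref{prop:integral} states that
\begin{equation}\label{eq:psi}
\int_M(S-n)\big(S^2+\kappa|P_0|^2\big)\geq\int_M\big(\Psi+\varepsilon S^2\big).
\end{equation}
For $\varepsilon=0$ this proves \eqref{eq:main}.

Now assume that $S\leq n$. Then \eqref{eq:psi} forces $\Psi=0$ and $(S-n)S^2=0$. By connectedness, $S=0$ everywhere or $S=n$ everywhere. In the second case equality holds in \eqref{eq:algebra} at each point, so the first normal spaces have dimension one. Therefore $Q=S^2=nS$, and \eqref{eq:simons} gives $\overline{\nabla}h=0$.

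The first normal spaces thus form a parallel line bundle. By Erbacher's reduction theorem \cite{Erbacher}, $M^n$ lies in a totally geodesic $\mathbb{S}^{n+1}$. Finally, the image of a closed minimal hypersurface of $\mathbb{S}^{n+1}$ with $S=n$ is a Clifford hypersurface \cite{CCK,Lawson}.
\end{proof}

\section{Proof of Main Theorem 2}\label{sec:two}

\subsection{An inequality for cubic forms}
In this subsection $\sigma$ is a totally symmetric trace-free cubic form on $\mathbb{R}^n$, $n\geq3$, with $S=|\sigma|^2=1$. We choose the frame so that $P=\diag(p_1,\dots,p_n)$, with $p=p_1$ the largest eigenvalue. For indices $j,l,m\geq2$ put
\[
\Theta=\sigma_{111},\qquad v_j=\sigma_{11j},\qquad L_{jl}=\sigma_{1jl},\qquad r_j=\sum_{l,m\geq2}\sigma_{jlm}^2,\qquad r=\sum_{j\geq2}r_j .
\]
With $x=1-p$, we then have
\begin{equation}\label{eq:px}
p=\Theta^2+2|v|^2+|L|^2,\qquad p_j=v_j^2+2|Le_j|^2+r_j,\qquad x=|v|^2+2|L|^2+r .
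\end{equation}
We say that $\sigma$ is of \emph{Calabi type} if $v=0$, $r=0$ and $L=-\frac{\Theta}{n-1}I$.

\begin{lemma}\label{lem:d}
The number $d=\frac{n}{n+2}-p$ is nonnegative, and it vanishes only if $\sigma$ is of Calabi type. If $n\geq4$, then $r\leq\frac{n+2}{n}d$.
\end{lemma}

\begin{proof}
Since $\tr L=-\Theta$, we have $|L|^2=|L_0|^2+\Theta^2/(n-1)$. Hence \eqref{eq:px} gives
\[
(n+2)d=nx-2p=(n-4)|v|^2+2(n-1)|L_0|^2+nr .
\]
The restriction of $\sigma$ to $e_1^\perp$ has trace $-v$, so $|v|^2\leq\frac{n+1}{3}r$ by \eqref{eq:traces}. For $n=3$ this shows that $-|v|^2+3r\geq\frac53r$. All statements follow.
\end{proof}

For trace-free symmetric $X$, define
\[
\cW(X)=\frac{n}{S_n}|X|^2-\cE(X),\qquad\text{and put}\qquad\theta=1-\frac{n}{S_n}=\frac{n-2}{n^2+n-2}.
\]
If $X=\diag(x_1,\dots,x_n)$, then \eqref{eq:diag} and Proposition \ref{prop:algebra} give
\begin{equation}\label{eq:W}
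\cW(X)=\sum_{i<j}\Big(\frac1{S_n}+k_{ij}\Big)(x_i-x_j)^2\geq-\theta|X|^2 .
\end{equation}

\begin{proposition}\label{prop:cubic}
Let $n=3$ and $\kappa=\frac{25}{8}$, or let $n\geq25$ and $\kappa=3$. Then
\[
\Phi:=Q-\frac{n+1}{S_n}-\kappa\,\cW(P_0)\leq0,
\]
and equality can hold only if $\sigma$ is of Calabi type.
\end{proposition}

\begin{proof}
\emph{Case 1: $n=3$.} From $\sum_{j\neq i}k_{ij}=-p_i$ we get $k_{12}=p_3-\frac12$, and similarly for the other pairs. Up to sign, $[A_i,A_j]_{kl}$ is the algebraic curvature tensor with sectional curvatures $k_{ij}$ and Ricci tensor $-P$. In dimension three its curvature operator is diagonal in our frame, so its squared norm is $4\sum_{i<j}k_{ij}^2=4|P|^2-1$. By \eqref{eq:gram}, $Q=5|P|^2-1$.

Let $s_2=p_1p_2+p_1p_3+p_2p_3$ and $s_3=p_1p_2p_3$. Since $S_3=\frac{10}{3}$, we obtain
\[
Q-\frac{4}{S_3}=\frac{14}{5}-10s_2,\qquad \cW(P_0)=\sum_{\text{cyclic}}\Big(p_3-\frac15\Big)(p_1-p_2)^2=\frac{11s_2-2}{5}-9s_3 .
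\]
Consequently,
\[
\Phi=\frac{81}{20}-\frac{135}{8}s_2+\frac{225}{8}s_3=-\frac{225}{8}\prod_{i=1}^3\Big(\frac35-p_i\Big),
\]
and the claim follows from Lemma \ref{lem:d}.

\smallskip
\emph{Case 2: $n\geq25$ and $p\leq\frac45$.} We have $|P|^2\leq p$ and $|P|^2\leq p^2+(1-p)^2$, which together give $|P|^2\leq\frac{17}{25}$. By \eqref{eq:gram}, $\sum\lambda_\alpha^2=|P|^2$. For $n\geq25$ we also have $c_3\geq\frac{17}{75}$ and $\theta\leq\frac{8}{225}$. Since $S_n<n+1$, Proposition \ref{prop:algebra} gives
\[
\Phi<3\theta|P_0|^2-c_3(1-|P|^2)\leq\frac{8}{75}\cdot\frac{17}{25}-\frac{17}{75}\cdot\frac{8}{25}=0 .
\]

\smallskip
\emph{Case 3: $n\geq25$ and $x<\frac15$.} Let $\sigma_{ij}$ be the vector with components $\sigma_{ijk}$. Put $a=|\sigma_{11}|^2$ and, for $j\geq2$,
\[
b_j=|\sigma_{1j}|^2,\qquad q_j=p_j-\frac{x}{n-1},\qquad z_j=\ip{\sigma_{11}}{\sigma_{jj}}+2b_j-\frac{2p-3a}{n-1}.
\]
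Since $\sum b_j=p-a$ and $\sum_{j\geq2}\sigma_{jj}=-\sigma_{11}$, we have $\sum q_j=\sum z_j=0$. Moreover, \eqref{eq:px} shows that
\begin{equation}\label{eq:ba}
2b_j=p_j+v_j^2-r_j,\qquad a=\frac{n-1}{n+2}-\eta,\qquad\text{where }\ \eta=\frac{3d+|v|^2-r}{2}.
\end{equation}

We first estimate $Q$. Consider the totally symmetric tensor
\[
U_{ijkl}=\tfrac13\big(\ip{\sigma_{ij}}{\sigma_{kl}}+\ip{\sigma_{ik}}{\sigma_{jl}}+\ip{\sigma_{il}}{\sigma_{jk}}\big).
\]
By \eqref{eq:gram}, we have $3|U|^2=|P|^2+2\sum\tr(A_iA_jA_iA_j)$ and $Q=3|P|^2-2\sum\tr(A_iA_jA_iA_j)$. Hence
\[
Q=4|P|^2-3|U|^2 .
\]
The full double trace of $U$ equals $\frac23$. With $y=\Theta v+Lv$, we therefore have, for $j\geq2$,
\[
U_{1111}=a,\quad U_{111j}=y_j,\quad 3U_{11jj}=z_j+\frac{2p-3a}{n-1},\quad 3\sum_{l,m\geq2}U_{llmm}=3a+2-4p .
\]
The components $U_{111j}$ and $U_{11jj}$ occur four and six times in $|U|^2$, respectively. Applying \eqref{eq:traces} to the restriction of $U$ to $e_1^\perp$, we find
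\begin{equation}\label{eq:QGamma}
Q\leq\Gamma(p,a)+4|q|^2-2|z|^2-12|y|^2,
\end{equation}
where
\[
\Gamma(p,a)=4p^2+\frac{4(1-p)^2}{n-1}-3a^2-\frac{2(3a-2p)^2}{n-1}-\frac{(3a+2-4p)^2}{n^2-1}.
\]
At the point $(\frac{n}{n+2},\frac{n-1}{n+2})$, this quadratic polynomial satisfies
\[
\Gamma=\frac{n+1}{S_n},\qquad \frac{\partial\Gamma}{\partial p}=8\beta,\qquad\frac{\partial\Gamma}{\partial a}=-6\beta,\qquad\text{where }\ \beta=\frac{n-2}{n-1}.
\]
We expand around this point and discard two nonpositive second order terms, to get
\[
\Gamma(p,a)-\frac{n+1}{S_n}\leq\beta(6\eta-8d)+\frac{4n}{n-1}d^2-3\eta^2 .
\]
Lemma \ref{lem:d} gives $\eta\geq\frac{n-1}{n}d$. As $n\geq25$ and $d\leq x<\frac15$, the last two terms add up to at most $\frac32d^2\leq\frac{3}{10}d$. Thus
\begin{equation}\label{eq:Gamma}
\Gamma(p,a)-\frac{n+1}{S_n}\leq\beta\big(d+3|v|^2-3r\big)+\frac{3}{10}d .
\end{equation}

Next we estimate $\cW(P_0)$. Put $\gamma=1-\frac{n}{n-1}x$, so that $p_1-p_j=\gamma-q_j$ and $\frac{19}{24}\leq\gamma\leq1$. Observe that
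\[
\sum_{j\geq2}\Big(\frac1{S_n}+k_{1j}\Big)=\frac{n}{n+2}-p=d,\qquad\sum_{j\geq2}k_{1j}q_j=\ip{z}{q}-3\sum_{j\geq2}b_jq_j .
\]
Since $-\frac{x}{n-1}\leq q_j\leq x$, equation \eqref{eq:ba} gives $2\sum b_jq_j\geq|q|^2-\frac{x}{n-1}|v|^2-xr$. Hence, by \eqref{eq:W},
\begin{equation}\label{eq:Wlow}
\begin{split}
\cW(P_0)&=\gamma^2d-2\gamma\sum_{j\geq2}k_{1j}q_j+\cW\big(\diag(0,q_2,\dots,q_n)\big)\\
&\geq\gamma^2d-2\gamma\ip{z}{q}+3\gamma\Big(|q|^2-\frac{x}{n-1}|v|^2-xr\Big)-\theta|q|^2 .
\end{split}
\end{equation}

We combine \eqref{eq:QGamma}, \eqref{eq:Gamma} and \eqref{eq:Wlow} with $6\gamma\ip{z}{q}-2|z|^2\leq\frac92\gamma^2|q|^2$ and obtain
\begin{align*}
\Phi\leq{}&\Big(\beta+\frac3{10}-3\gamma^2\Big)d+\Big(\frac92(1-\gamma)^2+3\theta-\frac12\Big)|q|^2+(9\gamma x-3\beta)r\\
&+\Big(3\beta+\frac{9\gamma x}{n-1}\Big)|v|^2-12|y|^2 .
\end{align*}
Recall that $\gamma\geq\frac{19}{24}$, $\theta\leq\frac{8}{225}$, $9\gamma x\leq\frac95$ and $\beta=1-\frac1{n-1}\geq\frac{23}{24}$. So the coefficient of $d$ is less than $-\frac12$, the coefficients of $|q|^2$ and $r$ are negative, and the coefficient of $|v|^2$ is at most $3$.

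Finally, \eqref{eq:px} gives $\Theta^2-3|L|^2=1-3x+2r\geq\frac25$. In particular $|\Theta|>|L|$, and
\[
(|\Theta|-|L|)^2=\tfrac23\big(\Theta^2-3|L|^2\big)+\tfrac13\big(|\Theta|-3|L|\big)^2\geq\tfrac4{15}.
\]
Therefore $12|y|^2\geq12(|\Theta|-|L|)^2|v|^2\geq3|v|^2$. We conclude that $\Phi\leq-\frac12d$, and Lemma \ref{lem:d} completes the proof.
\end{proof}

\subsection{The global argument}

\begin{proof}[Proof of Main Theorem 2]
Let $\kappa$ be as in Proposition \ref{prop:cubic}. This value is allowed in Proposition \ref{prop:integral}. Applying Proposition \ref{prop:cubic} to $\sigma/\sqrt S$ where $S>0$, we obtain on all of $M^n$
\[
SQ+\kappa\,\cE(P_0)-(n+1)S^2-\kappa n|P_0|^2\leq\Big(\frac{S}{S_n}-1\Big)\big((n+1)S^2+\kappa n|P_0|^2\big)\leq0 .
\]
By Proposition \ref{prop:integral} with $\varepsilon=1$, both inequalities are equalities everywhere. So either $S=0$, or $S=S_n$ and $\sigma/\sqrt{S}$ is of Calabi type at every point.

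Consider the second case. There is a unit vector field $e_1$ such that the nonzero components of $\sigma$, up to symmetry, are
\[
\sigma_{111}=-\frac{n-1}{\sqrt n},\qquad\sigma_{1jj}=\frac1{\sqrt n}\quad(j\geq2).
\]
Equation \eqref{eq:gauss} gives $K(e_1\wedge e_j)=0$, and $p_2=\dots=p_n$. Hence $\cE(P_0)=n|P_0|^2$ by \eqref{eq:diag}, and the equality above becomes $Q=(n+1)S$. Now \eqref{eq:simons} shows that $\sigma$ is parallel. So is $e_1$, because it spans a simple eigenspace of $P$. Thus $M^n$ is locally a Riemannian product, with $e_1=\partial_s$ tangent to the first factor.

Let $F$ be a local horizontal lift of the immersion to $\mathbb{S}^{2n+1}\subset\mathbb{C}^{n+1}$, and identify tangent vectors with their images under $dF$. For $X,Y\perp e_1$, the flat connection $D$ satisfies
\[
D_{e_1}e_1=-i\frac{n-1}{\sqrt n}e_1-F,\qquad D_Xe_1=\frac{i}{\sqrt n}X,\qquad D_XY=\nabla_XY+\ip{X}{Y}\Big(\frac{i}{\sqrt n}e_1-F\Big).
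\]
For $u_1=nF-i\sqrt n\,e_1$ and $u_2=F+i\sqrt n\,e_1$, this gives
\[
\partial_su_1=\frac{i}{\sqrt n}u_1,\qquad \partial_su_2=-i\sqrt n\,u_2,\qquad D_Xu_1=(n+1)X,\qquad D_Xu_2=0,
\]
as well as $D_XY=\nabla_XY-\frac1n\ip{X}{Y}u_1$. So along the leaf $s=0$, the vector $u_2$ and the real span of $u_1,e_2,\dots,e_n$ are constant. These $n+1$ vectors are orthogonal for the Hermitian product, with $|u_1|^2=n(n+1)$ and $|u_2|^2=n+1$. After a unitary transformation we therefore have
\[
F=\frac{u_1+u_2}{n+1}=\frac{1}{\sqrt{n+1}}\big(\sqrt n\,e^{is/\sqrt n}y,\;e^{-i\sqrt n\,s}\big),\qquad y\in\mathbb{S}^{n-1}.
\]
This projects to the Calabi torus. Since minimal submanifolds are real analytic and $M^n$ is closed and connected, the image of $M^n$ is the whole Calabi torus.
\end{proof}

\section{Reformulation of the Main Theorems}\label{sec:reform}

Let $\tau=\sum_{i<j}K(e_i\wedge e_j)$ be the scalar curvature, normalized as in \cite{Chen}. By \eqref{eq:gauss}, $2\tau=n(n-1)-S$. Our theorems can thus be read as obstructions to minimal isometric immersions.

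\begin{MTonep}
Let $M^n$, $n\geq6$, be a closed connected Riemannian manifold with $2\tau\geq n(n-2)$. If $M^n$ is neither the unit sphere nor a Riemannian covering of a Clifford hypersurface, then it has no minimal isometric immersion into a unit sphere of any dimension.
\end{MTonep}

\begin{MTtwop}
Let $M^n$, with $n=3$ or $n\geq25$, be a closed connected Riemannian manifold with $2\tau\geq(n^2-1)(n-2)/n$. If $M^n$ is not a Riemannian covering of the totally geodesic $\mathbb{R}P^n$ or of the Calabi torus, then it has no minimal Lagrangian isometric immersion into $\mathbb{C}P^n$.
\end{MTtwop}

\begin{remark}
Some restriction on the dimension is needed in Main Theorem 1. The Veronese surface in $\mathbb{S}^4$ has $S=\frac43$, and the standard minimal embedding of $\mathbb{C}P^2$ in $\mathbb{S}^7$ has $S=4$.

For $n=4,5$, Proposition \ref{prop:algebra} gives $Q+4\,\cE(P_0)\leq\frac{n+6}{2n}(1+4|P_0|^2)$ when $S=1$. By Proposition \ref{prop:integral}, the condition $S<2n^2/(n+6)$ then forces $M^n$ to be totally geodesic, both in the spherical and in the Lagrangian case. This constant is $\frac{16}{5}$ for $n=4$ and $\frac{50}{11}$ for $n=5$.

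For $n\geq6$, inequality \eqref{eq:psi} with $\varepsilon=1$ shows that a closed minimal Lagrangian submanifold of $\mathbb{C}P^n$ with $S\leq n$ is totally geodesic. This bound differs from the conjectured one, $S_n=n+1-\frac2n$, by less than $1$.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BergerEbin} M. Berger and D. Ebin, Some decompositions of the space of symmetric tensors on a Riemannian manifold, \emph{J. Differential Geom.} 3 (1969), 379--392.

\bibitem{Chen} B.-Y. Chen, \emph{Pseudo-Riemannian geometry, $\delta$-invariants and applications}, World Scientific, 2011.

\bibitem{ChenOgiue} B.-Y. Chen and K. Ogiue, On totally real submanifolds, \emph{Trans. Amer. Math. Soc.} 193 (1974), 257--266.

\bibitem{ChenXu} Q. Chen and S. Xu, Rigidity of compact minimal submanifolds in a unit sphere, \emph{Geom. Dedicata} 45 (1993), 83--88.

\bibitem{CCK} S. S. Chern, M. do Carmo and S. Kobayashi, Minimal submanifolds of a sphere with second fundamental form of constant length, in \emph{Functional analysis and related fields}, Springer, 1970, 59--75.

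\bibitem{DVV} K. Dekimpe, J. Van der Veken and L. Vrancken, Minimal $\delta(2)$-ideal Lagrangian submanifolds and the Quaternionic projective space, arXiv:2301.05594.

\bibitem{Erbacher} J. Erbacher, Reduction of the codimension of an isometric immersion, \emph{J. Differential Geom.} 5 (1971), 333--340.

\bibitem{Lawson} H. B. Lawson, Local rigidity theorems for minimal hypersurfaces, \emph{Ann. of Math.} 89 (1969), 187--197.

\bibitem{LiLi} A.-M. Li and J. Li, An intrinsic rigidity theorem for minimal submanifolds in a sphere, \emph{Arch. Math. (Basel)} 58 (1992), 582--594.

\bibitem{LiuYang} H. Liu and L. Yang, An optimal pinching theorem on compact minimal submanifolds in the Euclidean spheres via eigenvalues of fundamental matrices, arXiv:2609.26309.

\bibitem{Lu} Z. Lu, Normal scalar curvature conjecture and its applications, \emph{J. Funct. Anal.} 261 (2011), 1284--1308.

\bibitem{LuoSun} Y. Luo and L. Sun, Rigidity of closed CSL submanifolds in the unit sphere, \emph{Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire} 40 (2023), 531--555.

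\bibitem{LSY} Y. Luo, L. Sun and J. Yin, An optimal pinching theorem of minimal Legendrian submanifolds in the unit sphere, \emph{Calc. Var. Partial Differential Equations} 61 (2022), Paper No. 192.

\bibitem{Nash} J. Nash, The imbedding problem for Riemannian manifolds, \emph{Ann. of Math.} 63 (1956), 20--63.

\bibitem{Simons} J. Simons, Minimal varieties in Riemannian manifolds, \emph{Ann. of Math.} 88 (1968), 62--105.

\bibitem{Walczak} P. Walczak, An integral formula for a Riemannian manifold with two orthogonal complementary distributions, \emph{Colloq. Math.} 58 (1990), 243--252.

\end{thebibliography}

\end{document}
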